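# Chains in Finite Partition Lattices: Five Links Suffice and Four Do Not

Claude

*Autonomous unpublished manuscript*

**Abstract.** The join of two equivalence relations identifies two elements when a chain of links connects them. Jónsson showed in 1953 that every lattice can be represented by equivalence relations so that four links always suffice, but his universe set is infinite. Pudlák and Tůma showed in 1980 that every finite lattice can be represented on a finite universe, but gave no bound on the number of links. This paper finds the exact bound for finite universes. Every finite lattice has a finite representation in which five links suffice, and a lattice with 88 elements shows that five cannot be lowered to four. The proofs are self-contained and include a new proof of the Pudlák–Tůma theorem.

**Contents**

1. Introduction to finite representations
2. Construction of five-link representations
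3. Concluding remarks

## 1 Introduction to finite representations

### 1.1 The idea of counting links

Ellerman's partition logic [2] studies partitions through the pairs that they distinguish or identify. A compound partition identifies a pair exactly when the pair is joined by a *falsifying chain*, along whose links a Boolean condition holds. One can then measure an operation by the number of links it needs. Ellerman shows that two suffice for implication and four for nand. He also notes that there is no bound for the lattice operation that closes up the union of two equivalence relations.

His tableaus can meet a demand for a chain in two ways. They can introduce new elements, which bring new demands, or they can use a *back-chain* of existing elements. A finite model must eventually meet every demand by a back-chain.

This paper counts links for a question that [2] does not consider. Suppose that a finite lattice is given and we are free to choose the partitions that represent it. How short can the chains be kept on a finite universe? We will build a finite reservoir in which every demand has many short back-chains. We then delete points until intersections behave correctly, and show that some back-chain survives for each demand.

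### 1.2 Representations and their types

We order equivalence relations by inclusion, which is opposite to the order in [2]. Thus meet is intersection, and join is the operation that needs chains.

A *representation* of a lattice $L$ on a set $X$ is a lattice embedding $e\mapsto{\sim_e}$ into the equivalence relations on $X$. It is *finite* if $X$ is finite. The classes of $\sim_e$ are the *$e$-blocks*, and $e$ is their *level*. A representation has *type $k-1$* if, whenever $x\sim_{a\vee b}x'$, there is an alternating chain

$$x\sim_a y_1\sim_b y_2\sim_a\cdots\ x'$$

with $k$ links. Points may repeat. So type 3 means four links and type 4 means five.

**Theorem 1 (Five links suffice).** *Every finite lattice has a finite representation of type 4.*

**Theorem 2 (Sharpness).** *There is a lattice with 88 elements that has no finite representation of type 3.*

| | Arbitrary universe | Finite lattice, finite universe |
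|---|---|---|
| A representation exists | Whitman [8] | Pudlák and Tůma [6] |
| Least type that always suffices | 3, Jónsson [4] | 4, Theorems 1 and 2 |

*Representation theorems with and without finiteness*

We begin with Theorem 2, since the obstruction explains the shape of the later construction.

### 1.3 Four links do not suffice

Fix a finite representation and a $c$-block $C$. For $u\le v\le c$, let $h_C(u,v)$ be the base 2 logarithm of the largest number of $u$-blocks in a single $v$-block inside $C$.

**Lemma 1 (Counting lemma).** *Suppose that the representation has type 3 and that all elements named below lie in an interval $[o,c]$.*

*(a) If $p,u\le v$ and $p\wedge u=o$, then $h_C(o,p)\le h_C(u,v)$.*

*(b) If $p\vee r=c$, then $h_C(o,c)\le 2h_C(o,p)+2h_C(o,r)$.*

*(c) If $a\le a'$, $b\le b'$, $a\vee b=c$ and $a'\wedge b=a\wedge b'=o$, then*
$$h_C(a,a')+h_C(b,b')\le h_C(o,c).$$

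Proof: (a) Distinct $o$-blocks in a $p$-block lie in distinct $u$-blocks of one $v$-block.

(b) Every $o$-block in $C$ is reached from a fixed point by links labelled $p,r,p,r$. A $p$-link offers at most $2^{h_C(o,p)}$ choices for the next $o$-block, and similarly for an $r$-link.

(c) Fix an $a'$-block $A'$ and a $b'$-block $B'$ in $C$. For each $a$-block $A\subseteq A'$ and $b$-block $B\subseteq B'$, a four-link chain from $A$ to $B$ supplies points
$$y_1\sim_b y_2\sim_a y_3,\qquad y_1\in A,\quad y_3\in B.$$
The $o$-block of $y_2$ determines the $b$-block of $y_1$. Since $y_1\in A'$ and $a'\wedge b=o$, it determines the $o$-block of $y_1$, and hence $A$. In the same way it determines $B$. Thus $C$ has at least as many $o$-blocks as there are pairs $(A,B)$. ∎

Proof of Theorem 2: Let $K_0$ be the chain $o_0<c_0$. Form $K_{t+1}$ from $K_t$ by adding a new bottom $o_{t+1}$, a new top $c_{t+1}$, and six elements between them:
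$$p_i<b_i',\qquad b_i<b_i'\qquad(i=1,2).$$
No other comparabilities are added. Then $K_5$ is a lattice with 42 elements.

Take two disjoint copies of $K_5$. To each add one element that lies below $c_0$ and the elements above $c_0$, and is comparable to nothing else. Call these two elements $r$ and $r'$. Finally add a common bottom $0$ and top $1$. The result is a lattice with 88 elements. In it $r\vee r'=1$, and $r\vee e=c_0\vee e$ for every $e$ in the copy belonging to $r$.

Suppose that this lattice has a finite representation of type 3. In either copy, let $C$ be a $c_{t+1}$-block. Since $p_1\vee p_2=c_{t+1}$, parts (b) and (a) of the lemma give an $i$ with
$$h_C(b_i,b_i')\ge h_C(o_{t+1},p_i)\ge\tfrac14h_C(o_{t+1},c_{t+1}).$$
Part (c), with $a=o_t$ and $a'=c_t$, then gives
$$h_C(o_t,c_t)\le\tfrac34h_C(o_{t+1},c_{t+1}).$$

Now fix a $1$-block and write $h$ for its counting function. Taking maxima over the blocks $C$ inside it and iterating, we get $h(o_0,c_0)\le(3/4)^5h(0,1)$ in both copies. By (a), this also bounds $h(0,r)$ and $h(0,r')$. By (b),
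$$h(0,1)\le4(3/4)^5h(0,1)=\tfrac{243}{256}h(0,1).$$
So $h(0,1)=0$ in every $1$-block. Hence ${\sim_0}={\sim_1}$, a contradiction. ∎

### 1.4 Why the blocks must have unequal sizes

Call a finite representation *uniform* if, for each $e$, all $e$-blocks contain the same number $2^{h(e)}$ of $0$-blocks. Representations by cosets of subgroups are examples.

**Proposition 1.** *No fixed number of links suffices for uniform representations of all finite lattices.*

Proof: Take two Boolean lattices with $m\ge2$ atoms each, and identify their bottoms and their tops. In a uniform representation, $a\wedge b=0$ implies $h(a\vee b)\ge h(a)+h(b)$. So each copy has an atom with $h\le h(1)/m$. These two atoms join to $1$. If $k$ links suffice, then $0<h(1)\le kh(1)/m$, so $k\ge m$. ∎

Thus short chains must be allowed to pass through unusually large blocks. Lemma 1(c) limits how large those blocks can be when they adjoin the blocks of the two endpoints. With five links there is a middle block that adjoins neither, and we will make it as large as necessary.

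## 2 Construction of five-link representations

### 2.1 Roomy arrangements

Fix a lattice $L$ with $n$ elements. List them as $0=e_0\prec e_1\prec\dots\prec e_{n-1}$ in an order extending the lattice order. Put $m_0=0$ and $m_{e_i}=1000^i$ for $i\ge1$. Then
$$\sum_{u\prec e}m_u<m_e/999\qquad(e\ne0).\tag{1}$$
Let $D=30\sum_e m_e$, choose a prime $q>(2n+3)D$, and let $V=\mathbb F_q^D$.

An *arrangement* is a family $(V_e)_{e\in L}$ of subspaces of $V$ with $V_0=0$ and $V_{e\wedge f}=V_e\cap V_f$. Nothing is required of joins. Write $d_e=\dim V_e$. The arrangement is *roomy* if:

- **(R1)** $d_e\ge30m_e$ for all $e$;
- **(R2)** $d_e-31m_e\le d_f-18m_f$ whenever $e<f$.

**Example.** Write $V=\bigoplus_uS_u$ with $\dim S_u=30m_u$, and put $V_e=\bigoplus_{u\le e}S_u$. By (1), $30m_e\le d_e\le31m_e$. So this arrangement is roomy.

In general $d_e$ may be far larger than $m_e$. What (R2) guarantees is a gap. If $k\not\le g$, then
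$$\dim\,(V_k+V_g)/V_g=d_k-d_{k\wedge g}\ge17m_k.\tag{2}$$

### 2.2 The cells of a five-link chain

Fix incomparable $a,b\in L$ and put $c=a\vee b$. Consider the labelled path
$$0\overset{a}{\text{---}}1\overset{b}{\text{---}}2\overset{a}{\text{---}}3\overset{b}{\text{---}}4\overset{a}{\text{---}}5.$$
For $e\in L$, cut each link whose label is not $\le e$. A *cell of level $e$* is a pair $(e,I)$, where $I$ is one of the resulting intervals. The cell is *old* if $I$ contains $0$ or $5$, and *new* otherwise.

| Level $e$ | Old cells | New cells |
|---|---|---|
| $e\ge c$ | $\{0,\dots,5\}$ | none |
| $e\ge a$, $e\not\ge b$ | $\{0,1\},\{4,5\}$ | $\{2,3\}$ |
| $e\ge b$, $e\not\ge a$ | $\{0\},\{5\}$ | $\{1,2\},\{3,4\}$ |
| $e\not\ge a$, $e\not\ge b$ | $\{0\},\{5\}$ | $\{1\},\{2\},\{3\},\{4\}$ |

*Cells at each level*

Order cells by $(e,I)\le(f,J)$ if $e\le f$ and $I\subseteq J$. The cells containing a given index form a copy of $L$. For two such cells, the meet $(f\wedge g,I\cap J)$ is also their greatest lower bound among all cells.

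Each new cell $(e,I)$ has a least old cell above it. Its level is $e\vee a$ if $I=\{1\}$ or $I=\{4\}$, and $e\vee c$ otherwise. This level is always strictly above $e$.

The five *link cells*, in order, are
$$(a,\{0,1\}),\quad B=(b,\{1,2\}),\quad A=(a,\{2,3\}),\quad B'=(b,\{3,4\}),\quad(a,\{4,5\}).$$

### 2.3 The chain lemma

Let $(V_e)$ and $(V'_e)$ be roomy arrangements with $V_e=V'_e$ for all $e\ge c$. Give an old cell $H$ of level $e$ the space $V(H)=V_e$ if it contains $0$, and $V(H)=V'_e$ if it contains $5$.

**Lemma 2 (Chain lemma).** *The new cells can be given subspaces $V(H)\subseteq V$ so that the following hold.*

*(i) For each index, the spaces of the cells containing it form a roomy arrangement.*

*(ii) $V(B)+V(A)+V(B')=V_c$.*

*(iii) Let $\Lambda$ be the space of sequences $(w_0,\dots,w_5)\in V^6$ with $w_0=w_5=0$ in which each $w_i-w_{i-1}$ lies in the space of the $i$-th link cell. For every new cell $E$ and index $i$ in $E$, some member of $\Lambda$ has $w_i\notin V(E)$.*

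Proof: We assemble the spaces from subspaces called *pieces*. Each piece has a new cell as its *home*. It is chosen inside the space of the least old cell above its home, which we call its *container*.

- Each new cell $H$ of level $e$ is home to a *small piece* $S_H$ of dimension $30m_e$.
- The cells $B,A,B'$ are also home to *large pieces* $U,U_0,U'$ of dimensions $\mu,\ d_c-2\mu,\ \mu$, where
$$\mu=\min\bigl(16m_c,\lfloor d_c/3\rfloor\bigr).$$

The large pieces have container $V_c$. By (R1), $10m_c\le\mu\le d_c-2\mu$.

A piece is *under* a cell if its home is $\le$ that cell. For new $H$, define $V(H)$ as the sum of the pieces under $H$. A piece under an old cell lies in that cell's space.

There are at most four new cells on each level. By (1), for $e\ne0$,
$$\text{the small pieces of levels}\prec e\text{ have total dimension less than }m_e.\tag{3}$$

Call a piece a *left piece* if the interval of its home lies in $\{1,2,3\}$. The containers of left pieces belong to the first arrangement $(V_e)$.

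*Step 1: choosing the pieces.* We require the following conditions, together with the mirror images of (α) and (β) under $i\mapsto5-i$.

- **(α)** The left pieces are independent, that is, their sum is direct.
- **(β)** For each $g\in L$, let $G$ be the cell of level $g$ containing $0$. The left pieces other than $U_0$ that are not under $G$ are independent modulo $V_g$.
- **(γ)** $U+U_0+U'=V_c$.

We first show that each condition can be met separately. Condition (γ) can be met because the three dimensions add up to $d_c$. For the others, choose the pieces in the order $\prec$ of their levels, placing the large pieces at position $c$. No small piece has level $c$.

In (β), each piece concerned has a container $V_k$ with $k\not\le g$. By (2), that container has dimension at least $17m_k$ modulo $V_g$. When a small piece of level $e$ is reached, it and its predecessors have total dimension at most $(120+1+16)m_e$. This is at most $17m_k$, since $k>e$. When $U$ is reached, the total is at most $m_c+16m_c$ by (3), and $k=c$. So there is always room for the next piece.

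In (α), choose the small pieces preceding $c$ in the same way, taking $g=0$. Their total dimension is less than $m_c\le\mu$. Hence $V_c$ has room for $U$ and $U_0$, whose dimensions add up to $d_c-\mu$. Each later small piece has a container $V_k$ with $k\succ c$, so $k\not\le c$. By (2), it can be chosen independent modulo $V_c$ and the earlier small pieces. This gives (α).

To meet all conditions together, specify each piece by a list of vectors in its container, with the coordinates as unknowns. Each condition says that a list of vectors is independent modulo a fixed subspace. Since it can be met, it is implied by the nonvanishing of some minor that is a nonzero polynomial of degree at most $D$. There are $2n+3$ conditions, and $q>(2n+3)D$. The product of these polynomials therefore has a point over $\mathbb F_q$ where it does not vanish.

By symmetry, it remains to verify (i) for the indices $1$ and $2$, and then (ii) and (iii).

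*Step 2: intersections.* Let $F,G$ be cells containing $i\in\{1,2\}$, and let $H$ be their meet. We show that $V(F)\cap V(G)=V(H)$.

If both are old, they both contain $0$, and the claim holds in the first arrangement. If both are new, all pieces under them are left pieces. By (α), the intersection is the sum of the pieces under both, which is $V(H)$.

Suppose that $F$ is new and $G$ is old. Then $H$ is new and $V(H)\subseteq V(G)$. The remaining pieces under $F$ are not under $G$. The piece $U_0$ is not among them: if it is under $F$, then $i=2$, so $G$ has level at least $c$ and $U_0$ is under $G$. By (β), the remaining pieces are independent modulo $V(G)$. The claim follows.

The cell of level $0$ containing $i$ has space zero, so we have an arrangement.

*Step 3: roominess.* Condition (R1) holds at a new cell because of its own small piece. Condition (R2) is inherited for two old cells. For two new cells $E<F$, condition (α) gives $\dim V(F)\ge\dim V(E)+30m_f$, where $f$ is the level of $F$. This implies (R2).

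Now let $E<G$, where $E$ is new of level $e$ and $G$ is old of level $g$. By (3), the small pieces under $E$ have total dimension at most $31m_e$. If no large piece is under $E$, then
$$\dim V(E)-31m_e\le0\le d_g-18m_g.$$

Otherwise exactly one large piece is under $E$, its dimension is at most $d_c-2\mu$, and $g\ge c$. It is enough to prove
$$d_c-2\mu\le d_g-18m_g.$$
There are three cases.

- If $g=c$, this follows from $2\mu\ge20m_c$.
- If $g>c$ and $\mu=16m_c$, then $d_c-2\mu\le d_c-31m_c\le d_g-18m_g$ by (R2).
- If $g>c$ and $\mu<16m_c$, then $d_c<48m_c\le12m_g\le d_g-18m_g$ by (R1).

This proves (i). The spaces of $B,A,B'$ lie in $V_c$, so (ii) follows from (γ).

*Step 4: moving the new cells.* If a cell $E$ contains two adjacent indices, the corresponding entries of any member of $\Lambda$ agree modulo $V(E)$. So it suffices to treat one index of each new cell.

Suppose that $E$ contains $1$. Its level is not above $a$, so (i) and (2) give a vector $w\in V_a\setminus V(E)$. Write $-w=u+u_0+u'$ using (γ). Then
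$$(0,\ w,\ w+u,\ w+u+u_0,\ 0,\ 0)\in\Lambda$$
has the required property.

Suppose that $E$ contains $2$ but not $1$. Take a nonzero $w\in S_B$ and write $w=u+u_0+u'$. Then
$$(0,\ 0,\ w-u,\ u',\ 0,\ 0)\in\Lambda.$$
Neither $S_B$ nor $U$ is under $E$, so (α) gives $w-u\notin V(E)$. The remaining cases are mirror images. ∎

### 2.4 A finite reservoir of back-chains

A *profile* consists of a roomy arrangement and a *tag function* $t:L\to\{1,\dots,6\}$. Let $\Delta$ be the number of profiles. For a positive integer $N$, let $Y$ be the set of pairs $(\tau,v)$, where $\tau$ is a profile and $v\in V^N$. Note that $\Delta$ does not depend on $N$.

Define $(\tau,v)\sim_e(\tau',v')$ to mean that

- the profiles have the same space and the same tag at every level $f\ge e$, and
- $v-v'\in V_e^N$.

These are equivalence relations, and $e\le f$ implies ${\sim_e}\subseteq{\sim_f}$. We regard each block as carrying its level. The relations need not preserve meets, but the failure is bounded independently of $N$.

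**Lemma 3.** *The intersection of an $f$-block and a $g$-block of $Y$ is a union of at most $\Delta$ blocks of level $f\wedge g$.*

Proof: It is a union of such blocks by monotonicity. If two of its points have the same profile, their vectors differ by an element of $V_f^N\cap V_g^N=V_{f\wedge g}^N$. So they lie in the same $(f\wedge g)$-block. ∎

For a five-link chain $x,y_1,\dots,y_4,x'$ with labels $a,b,a,b,a$, call the $e$-block of $y_i$ *new* if the cell of level $e$ containing $i$ is new.

**Lemma 4 (Back-chain lemma).** *Let $a,b$ be incomparable and let $x\sim_{a\vee b}x'$ in $Y$. There is a list of at least $q^N/(4n)$ five-link chains from $x$ to $x'$ with the following properties.*

*(a) A new block of a listed chain contains neither $x$, nor $x'$, nor any point of another listed chain.*

*(b) Within a listed chain, if the $e$-block of $y_i$ is new and contains $y_j$, then $i$ and $j$ lie in the same cell of level $e$.*

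Proof: Apply Lemma 2 to the arrangements of $x$ and $x'$. Give old cells the tags of the corresponding endpoint. At each level, give the new cells distinct tags that differ from the tags of both endpoints at that level. Six tags suffice. The cells containing $i$ now define a profile $\tau_i$, for $i=1,\dots,4$.

Let $v_0$ and $v_5$ be the vectors of $x$ and $x'$. The points $y_i=(\tau_i,v_i)$ form a chain exactly when each $v_i-v_{i-1}$ lies in the $N$-th power of the corresponding link space. Since $v_5-v_0\in V_c^N$, Lemma 2(ii) gives a solution. The set of all solutions is then a coset of $\Lambda^N$.

The tags ensure (b) for every solution. They also keep new blocks away from $x$ and $x'$, and keep blocks from different cells distinct, even across different solutions.

For a new cell $E$ containing $i$, the corresponding block is determined by $v_i+V(E)^N$. By Lemma 2(iii), at most a fraction $q^{-N}$ of the solutions give any one such block. There are at most $4n$ new cells. Choose solutions greedily, each time discarding all solutions that share a new block with the chosen one. Each choice discards at most a fraction $4nq^{-N}$ of the original set, so at least $q^N/(4n)$ choices are made. ∎

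### 2.5 Deleting points: proof of the five-link theorem

Proof of Theorem 1: Enlarge the given lattice by a new bottom, a new top, and one element $*$ incomparable with every original element. Call the result $L$ and construct $Y$ as above.

For each $f,g\in L$ and each intersecting pair $(F,G)$ consisting of an $f$-block and a $g$-block, choose one of the $(f\wedge g)$-blocks in $F\cap G$. Make these choices uniformly and independently.

A point *passes the test* at $(f,g)$ if it lies in the block chosen for its own $f$-block and $g$-block. Let $X$ be the set of points that pass all $n^2$ tests. Whatever the choices, on $X$ we have
$${\sim_f}\cap{\sim_g}={\sim_{f\wedge g}}.\tag{4}$$
By Lemma 3, any fixed point belongs to $X$ with probability at least $\Delta^{-n^2}$.

Fix incomparable $a,b$ and points $x\sim_cx'$ of $Y$, where $c=a\vee b$. Take the list of chains from Lemma 4. Call a test of $y_i$ *new* if at least one of its two blocks is new. Every other test of $y_i$ is also a test of $x$ or of $x'$, with the same required outcome. So if $x,x'\in X$ and a listed chain passes its new tests, the whole chain lies in $X$.

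The new tests of one chain do not conflict. Indeed, suppose that $y_i$ and $y_j$, with $i\ne j$, share their $f$-block and their $g$-block, and that the $f$-block is new. By Lemma 4(b), $i$ and $j$ lie in one new cell of level $f$. Hence they are adjacent, and one of them is $2$ or $3$.

They also lie in one cell of level $g$. This follows from Lemma 4(b) if either of their cells at that level is new. Otherwise $2$ or $3$ lies in an old cell of level $g$, which forces $g\ge c$. Thus the label of the link between $i$ and $j$ is at most $f\wedge g$, and both points require the same choice.

A listed chain therefore passes its new tests with probability at least $\Delta^{-4n^2}$. By Lemma 4(a), the new tests of different listed chains involve disjoint sets of random choices. The probability that no listed chain passes is at most
$$\exp\!\left(-\frac{q^N}{4n\,\Delta^{4n^2}}\right).$$
There are at most $n^2\Delta^2q^{2DN}$ choices of $(a,b,x,x')$. So the probability that some list has no passing chain tends to zero as $N\to\infty$. For large $N$ it is less than $\Delta^{-n^2}$. We may therefore fix the choices so that $X$ is nonempty and every list has a passing chain.

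Restrict the relations to $X$. They preserve meets by (4). For incomparable $a,b$, any two points related by $\sim_{a\vee b}$ are joined by a five-link chain in $X$. For comparable $a,b$ this is immediate. Hence joins are preserved, with five links sufficing.

Finally, let $a$ be an original element and let $x\in X$. Take $b=*$ and $x'=x$. A passing chain supplies $y_1\in X$ such that $x\sim_e y_1$ holds exactly when $e\ge a$, by Lemma 4(a). So $a\not\le e$ implies ${\sim_a}\not\subseteq{\sim_e}$. The homomorphism is therefore injective on the original lattice, and is a finite representation of it of type 4. ∎

## 3 Concluding remarks

The subject begins with Whitman's theorem that every lattice is a lattice of equivalence relations [8]. Jónsson [4] introduced types, proved that type 3 always suffices, and showed that type 2 characterizes the modular lattices. His construction adjoins a fresh chain for each demand and repeats the process indefinitely. The pattern of cells in Section 2.2 is the five-link version of his fresh chain. Type 1 has its own literature, including Haiman's proof theory [3]; Worley [9] gives a recent survey.

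The closest earlier result is the theorem of Pudlák and Tůma [6], proved by their method of regraphs. They end their paper by asking for a better understanding of the finite embeddings of a given lattice. I know of no published bound on the type of these embeddings. Theorems 1 and 2 give the best possible bound, without using their theorem. The negative solution recently announced for the finite lattice representation problem [5] concerns full congruence lattices of finite algebras, a stronger requirement than the embeddings considered here.

Ellerman [2] asks a similar question about the number of links in a falsifying chain, and the chains of Section 2.4 resemble his back-chains, whose name they borrow. Two standard tools are used. The simultaneous choice of pieces is the usual nonvanishing argument for polynomials [7], and Section 2.5 is a form of the probabilistic deletion method [1]. The ingredient specific to the five-link bound is roominess. It permits a very large middle block while leaving enough space to repeat the construction at every point of the chain.

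No attempt has been made to minimize the universe. Since $D=2^{O(n)}$ and $\Delta\le6^nq^{nD^2}$, one may take $q=2^{O(n)}$ and $N=O(n^3D^2)$. This gives at most $2^{2^{O(n)}}$ points.

The finite counterpart of Jónsson's other theorem is not settled here. The lattice of Theorem 2 is not modular, and the methods above do not decide whether every finite modular lattice has a finite representation of type 2.
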